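\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\sh}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\stm}[2]{\medskip\noindent{\bf #1.}\ {\it #2}\medskip}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\fP}{\mathfrak P}\newcommand{\fK}{\mathfrak K}
\newcommand{\CC}{\mathbf C}\newcommand{\ZZ}{\mathbf Z}\newcommand{\QQ}{\mathbf Q}
\newcommand{\LL}{\mathbf L}\newcommand{\MM}{\mathbf M}\newcommand{\bA}{\mathbf A}
\newcommand{\HH}{\mathbf H}\newcommand{\FF}{\mathbf F}
\newcommand{\bbq}{\bar{\mathbf Q}_\ell}\newcommand{\om}{\omega}
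\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\begin{document}
\title{On the modular unipotent representations of simple $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $G$ be a split simple adjoint group over a nonarchimedean local field with residue field $F_q$. In characteristic zero, the irreducible unipotent representations of the inner forms of $G$ were classified by Lusztig \cite{L4}, after those with Iwahori fixed vectors had been treated in \cite{KL}. They are indexed by conjugacy classes of triples $(u,s,\phi)$. Here $u,s$ are commuting elements of the dual group, unipotent and semisimple respectively, and $\phi$ is an irreducible representation of the group of components of their centralizer. With coefficients in $\bar F_\ell$ ($\ell$ prime to $q$), a classification of this kind was obtained for $GL_n$ by Vign\'eras \cite{V1,V2} and for its inner forms by M\'{\i}nguez and S\'echerre \cite{MiS}. For general $G$ the hard case is the one where $\ell$ divides $|G(F_q)|$; for the other primes see \cite{DHKM}. In that case the Hecke algebras used in \cite{L4} are specialized at a root of unity. They can have too few simple modules (see \cite{X}) and they need not detect all irreducible representations. Zhu \cite{Z} has described the derived category of unipotent representations by means of coherent sheaves, but this does not provide a list of the irreducible ones. As far as we know, no such list was available outside type $A$ and a few groups of small rank.

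In this paper we prove that the classification by triples remains valid in characteristic $\ell$, once $\ell$ exceeds a bound depending only on the root system of $G$. The bound does not involve $q$, so that $q$ may have any order modulo $\ell$. Moreover, the representations in characteristic zero for which $s$ has finite order prime to $\ell$ have a unitriangular decomposition matrix (see 2.4(iii)). This is a $p$-adic counterpart of the theorem of Brunat, Dudas and Taylor \cite{BDT} on finite reductive groups. There are two limitations. Our bound is not explicit. Also, the triple attached to a representation is defined here by a direct construction, and we do not compare it in characteristic zero with the one in \cite{L4}; that classification enters only through a dimension count (see 1.4).

In \cite{L1}, and for disconnected groups in \cite[2.20]{L5}, the unipotent representations of a finite reductive group are sorted into two-sided cells with the help of a single intersection cohomology space of a Deligne--Lusztig variety, the one in degree $|w|-a(w)$. We apply this principle to a category built from the affine Hecke category, in which $q$ becomes a variable. The extreme degree turns out to classify the simple modules of that category for every nonzero value of the variable (see 2.8). The restrictions to maximal compact subgroups, whose reductive quotients are disconnected, then tell us which simple modules come from the $p$-adic group. The use of the $a$-function to control simple modules and decomposition numbers of Hecke algebras goes back to \cite[III]{L2} and \cite{G1}. For finite reductive groups in characteristic zero, the statement corresponding to 2.8 is due to Lusztig \cite{L6}; see also \cite{Re}, and \cite{BKK,MMMTZ} for related uses of the asymptotic category. The link with characteristic $\ell$ rests on results of Eteve and Zhu recalled in 1.11, and the idea of letting $q$ vary in that setting is taken from \cite{E3}.

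{\it Notation.} The prime $\ell$ never divides $q$. We write $\Lambda$ for the ring of integers of $\bbq$ and $k$ for its residue field. Let $\cA=\CC[v,v^{-1}]$. The product in a monoidal category is written as juxtaposition, and $X^*$ is a dual of $X$, taken on the side which the formula requires. A module over a linear category is a covariant linear functor.

\section*{1. Preliminaries}

\sh{1.1} Let $\FF$ be our local field and $\FF'$ its completed maximal unramified extension, with Frobenius map $Fr$. Let $W$ be the extended affine Weyl group of $G$, with simple reflections $S$ and length function $w\mapsto|w|$. Let $\Omega$ be the subgroup of elements of length zero and $W_0$ the finite Weyl group. For $J\subsetneq S$ we have a finite subgroup $W_J\subset W$ and a parahoric subgroup $P_J\subset G(\FF')$ with reductive quotient $\bar P_J$. We set $I=P_\emptyset$. As $G$ is adjoint, $\Omega$ lifts to a subgroup of $G(\FF)$ which permutes a set of root vectors for the simple affine roots. Thus $\Omega$ acts on the collection of pinned groups $\bar P_J$.

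For $\om\in\Omega$ let $G_\om$ be the fixed group of $\mathrm{Ad}(\om)Fr$ on $G(\FF')$. These are the pure inner forms of $G$. If $\om J=J$ we define $P_{J,\om}$ and $\bar P_{J,\om}$ in the same way. For a smooth representation $V$ of $G_\om$, let $V_J$ be the $\bar P_{J,\om}$-module of vectors fixed by the pro-unipotent radical of $P_{J,\om}$.

Let $\fK$ be the set of pairs $K=(J,\Omega')$ with $J\subsetneq S$ and $\Omega'$ a subgroup of $\Omega$ stabilizing $J$. We set $W_K=W_J\rtimes\Omega'$ and $\bar K_\om=\bar P_{J,\om}\rtimes\Omega'$ for $\om\in\Omega'$. The group $\bar K_\om$ acts on $V_J$. Every maximal compact subgroup of $G_\om$ is conjugate to some $P_{J,\om}\rtimes\Omega'$. The next result is proved in \cite{La}, on the basis of \cite{MeS}.

\stm{Theorem 1.2}{Take coefficients in a commutative ring in which $q$ is invertible. Then $V\mapsto(V_J)$ is an equivalence from the category of representations of $G_\om$ of depth zero to the category of $\Omega$-equivariant families of $\bar P_{J,\om}$-modules $V_J$ (where $\om J=J$), endowed with transitive identifications of $V_J$ with the Harish-Chandra restriction of $V_{J'}$ for $J\subset J'$.}

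The second category depends on $\FF$ only through $q$. From now on we therefore take $\FF=F_q((t))$.

A representation $V$ over $\bbq$ of depth zero is {\it unipotent} if all $V_J$ are sums of unipotent representations. An irreducible $V$ over $k$ is {\it unipotent} if some $V_J$ has a simple submodule which occurs in the reduction of a unipotent representation of $\bar P_{J,\om}$. Let $\cU$ (resp.\ $\cU_\ell$) be the set of irreducible unipotent representations over $\bbq$ (resp.\ $k$) of the various $G_\om$, up to isomorphism.

\sh{1.3} For each unipotent class in the complex dual group of $G$ we choose a representative $u$ and a maximal reductive subgroup $\Gamma_u$ of its centralizer. Let $a(u)$ be the dimension of the variety of Borel subgroups containing $u$; the larger the class, the smaller is $a(u)$. For a semisimple $s\in\Gamma_u$ let $Z(s)$ be its centralizer in $\Gamma_u$.

Let $\tilde\fP$ be the set of triples $\xi=(u,s,\phi)$ up to $\Gamma_u$-conjugacy, where $\phi$ is an irreducible algebraic representation of $Z(s)$. We set $a(\xi)=a(u)$. Let $\fP\subset\tilde\fP$ be the subset where $\phi$ is trivial on the identity component $Z(s)^0$. Let $\fP_\ell\subset\fP$ be the subset where $s$ has finite order prime to $\ell$. For large $\ell$ this is the same as the set $\fP$ formed with the dual group over $k$.

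There are finitely many conjugacy classes of triples $j=(u,Z(s),\phi)$ arising from $\fP$. For such $j$ let $D_j$ be the centre of $Z(s)$, a diagonalizable group. The elements of $D_j$ whose centralizer is exactly $Z(s)$ form the complement $D'_j$ of finitely many closed subgroups. We have
\[\fP=\bigsqcup_jD'_j/N_j,\tag{a}\]
where the finite group $N_j$, the normalizer of $(Z(s),\phi)$ modulo $Z(s)$, acts on $D_j$ by automorphisms. The right hand side is described in terms of character groups. Hence it defines a set $\fP(k')$ for any algebraically closed field $k'$, and the Teichm\"uller lifting identifies $\fP(k)$ with $\fP_\ell$.

Now consider triples $(u,s,h)$ with $s,h$ commuting semisimple elements of $\Gamma_u$. Let $\cY$ be their set of classes for the equivalence relation generated by conjugacy and by $(s,h)\sim(st,ht')$, where $t,t'$ lie in a torus centralizing $s$ and $h$. This set is finite and is not changed by extending $\CC$ to a larger algebraically closed field. For $\xi=(u,s,\phi)\in\fP$ we set
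\[[\xi]=|Z(s)/Z(s)^0|^{-1}\sum_h\mathrm{tr}(h^{-1},\phi)\,(u,s,h)\in\CC[\cY],\]
where $h$ runs over semisimple representatives of the components of $Z(s)$. We have
\[[\xi]\ne0.\tag{b}\]
For this it is enough to see that the condition $h\in Z(s)^0$ is preserved by our equivalence relation. If it holds, and if $T$ is a torus centralizing $s$ and $h$, then $T$ and $h$ lie in a common torus $T'\subset Z(s)$. Hence $ht'\in T'\subset Z(st)^0$ for $t,t'\in T$.

The following consequence of \cite{L4} is contained in \cite[Theorem 1.1]{ACR}.

\stm{Theorem 1.4}{To $V\in\cU$ attach the collection of characters of the $\bar K_\om$-modules $V_J$. These collections span a vector space of dimension $|\cY|$.}

\sh{1.5} Let $Fl=G(\FF')/I$. For $w\in W$ let $\LL_w$ be the simple perverse sheaf attached to the orbit $IwI/I$. Let $\cH$ be the category of finite sums of objects $\LL_w[-n]$ in the $I$-equivariant derived category. It is a rigid monoidal category under convolution. We regard $\Omega$ as a group of objects of $\cH$. The category $\cH$ has a presentation over $\QQ$ which involves only the root system \cite[Part III]{RW}. We therefore view it as a $\CC$-linear category independent of $q$ and $\ell$. Let $\cH_J$, $\cH_J\om$, $\cH_K$ be the subcategories defined by $W_J$, $W_J\om$, $W_K$.

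We say that $\LL_w[-n]$ has {\it degree} $n$. Its dual is $\LL_{w^{-1}}[n]$. We shall use the following facts.

(a) A nonzero morphism $X\to X'$ of indecomposable objects is either an isomorphism (unique up to a scalar), or $\deg X>\deg X'$.

(b) Let $\Sigma'\subset\Sigma$ be closed unions of orbits. On objects of $\cH$ supported on $\Sigma$, restriction to $\Sigma-\Sigma'$ is full. It kills exactly the morphisms which factor through an object of $\cH$ supported on $\Sigma'$. (Remove one closed orbit at a time and use parity vanishing.)

(c) The restriction of an object of $\cH$ to $P_J\om$ lies in $\cH_J\om$ (see \cite{Br}).

Let $\eta\in H^2_I(Fl)$ be the class which vanishes at the points $\alpha I$ ($\alpha\in\Omega$) and has degree $1$ on each Schubert curve. It is ample. Its inverse image under the convolution map is the sum of its inverse images from the two factors, as one checks on the cells of dimension $\le1$. So we have natural morphisms $\eta_X:X\to X[2]$ with $\eta_{XY}=\eta_XY+X\eta_Y$.

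\sh{1.6} Let $a:W\to\mathbf N$ be the function of \cite{L2}. We call $a(w)$ the {\it level} of $\LL_w[-n]$. Every summand of $\LL_x\LL_y$ has level $a\ge\max(a(x),a(y))$ and degree in $[-a,a]$.

Fix $a$, and let $\bar\cH$ be the quotient of $\cH$ by the objects of level $>a$. In $\bar\cH$, the sums of objects of level $a$ and degree $\ge a$ are closed under convolution, and those of degree $>a$ form an ideal. The quotient is a semisimple monoidal category $\cJ_a$, the category of \cite{L3} transported by Verdier duality. Its simple objects are the $\LL_w[-a]$ with $a(w)=a$. Its product $X\odot Y$ is the summand of $XY$ of degree $a$. Let $\cJ_{K,a}$ be the similar category for $\cH_K$.

Let $K=(J,\Omega')\in\fK$. Write $w\in W$ as $yx$ with $y\in W_J$ and $x$ minimal in $W_Jw$, and set $a_J(w)=a(y)$. Then $\LL_w$ is a summand of $\LL_y\LL_x$. Let $(T_w)$, $(C_w)$ be the standard and Kazhdan--Lusztig bases of the Hecke algebra. By \cite{G2}, the $C_w$ with $a_J(w)\ge b$ span the same $\ZZ[v^{-1}]$-module as the $C_yT_x$ with $a(y)\ge b$. This implies:

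(a) The objects $\LL_w$ with $a_J(w)\ge b$ generate a subcategory stable under $\cH_K$ on the left and under $\cH$ on the right. For $y\in W_K$ and $x\in W$, each summand $\LL_w[-n]$ of $\LL_y\LL_x$ satisfies $a_J(w)\ge a(y)$ and $|n|\le a_J(w)$.

Fix also $b$, and let $\cM$ be the quotient of $\bar\cH$ by the objects with $a_J(w)>b$. Let $\cN\subset\cM$ be the semisimple category whose simple objects are the $\LL_w[-a]$ with $a(w)=a$, $a_J(w)=b$. Taking summands of degree $a$ makes $\cN$ a $(\cJ_{K,b},\cJ_a)$-bimodule category. By 1.7 below, $\cJ_a$ is rigid, and so is its subcategory $\cJ_{K,a}$. Hence, as a right module category, $\cN$ is $e\odot\cJ_a$ for a summand $e$ of the unit object. The left action is therefore given by a functor compatible with the products,
\[\varphi=\varphi_{K,b}:\cJ_{K,b}\to e\odot\cJ_a\odot e.\]

The next result is \cite[Theorem 4]{BO}, combined with \cite[IV]{L2}. We fix the equivalence once and for all.

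\stm{Theorem 1.7}{The monoidal category $\cJ_a$ is the direct sum, over all $u$ with $a(u)=a$, of the categories of finite dimensional $\Gamma_u$-equivariant $B_u$-bimodules. Here $B_u$ is a finite dimensional semisimple algebra with an algebraic action of $\Gamma_u$.}

\sh{1.8} Let $\cM$ be any additive bimodule category over two monoidal categories. For objects $X,Y$ of these, let $P_\cM(X,Y)$ be the vector space spanned by symbols $[C,f]$, where $C\in\cM$ and $f:C\to XCY$. They are linear in $f$, and they satisfy $[C,fg]=[C',(XgY)f]$ for $g:C\to C'$ and $f:C'\to XCY$. This space is functorial in $X$ and $Y$. There are also commuting {\it rotations}
\[P_\cM(X_1X_2,Y)\to P_\cM(X_2X_1,Y),\qquad[C,f]\mapsto[X_2C,X_2f],\]
\[P_\cM(X,Y_1Y_2)\to P_\cM(X,Y_2Y_1),\qquad[C,f]\mapsto[CY_1,fY_1].\]
The relations show the following.

(a) If $C$ is a direct sum, then $[C,f]$ is the sum of the symbols of the diagonal blocks of $f$. If $\cM'$ is a stable full additive subcategory, then $P_\cM\to P_{\cM/\cM'}$ is onto, and its kernel is spanned by the $[C,f]$ with $C\in\cM'$.

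The {\it tube category} of a rigid monoidal category $\cC$ has the same objects as $\cC$. The morphisms $X\to X'$ are the elements of $P_\cC(X',X^*)$. We write them as $[C,f]$ with $f:CX\to X'C$, and we compose by the rule $[C',f'][C,f]=[C'C,(f'C)(C'f)]$. It is well known that a module over the tube category is the same as a linear functor $M$ on $\cC$ with natural isomorphisms (rotations) $r_{X,Y}:M(XY)\to M(YX)$ such that $r_{X,YU}=r_{UX,Y}r_{XY,U}$. This description mentions neither the unit nor duals.

The module $P_\cC(-,Y)$ is represented by $Y^*$. We have:

(b) Any morphism $P_\cC(-,Y)\to P_\cC(-,Y')$ is a sum of composites of rotations in the second variable and of maps induced by morphisms of $\cC$.

Indeed, it is a sum of maps attached to morphisms $YC\to CY'$. Such a map is the composite of $Y\to CY'C^*$, a rotation, and $Y'C^*C\to Y'$.

\sh{1.9} Let $X$ be an equivariant $B_u$-bimodule and let $s\in\Gamma_u$. Let $\cF_s(X)$ be the quotient of $X$ by the elements $x\beta-s(\beta)x$ with $x\in X$, $\beta\in B_u$. These spaces are the fibres of a conjugation equivariant vector bundle $\cF(X)$ on $\Gamma_u$. The rotations $x\otimes y\mapsto s(y)\otimes x$ make $\cF_s$ a module over the tube category of $\cJ_{a(u)}$, with an action of $Z(s)$. We note:

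(a) The composite of two rotations $\cF_s(X\odot Y)\to\cF_s(Y\odot X)\to\cF_s(X\odot Y)$ is the action of $s$.

For $\xi=(u,s,\phi)\in\tilde\fP$ we set $z_\xi=\Hom_{Z(s)}(\phi,\cF_s)$. We show:

(b) The $z_\xi$ with $a(\xi)=a$ are precisely the simple modules over the tube category of $\cJ_a$, without repetition.

For the category of representations of $\Gamma_u$, the Peter--Weyl theorem identifies morphisms in the tube category with morphisms of equivariant vector bundles on $\Gamma_u$. The modules are then the equivariant quasicoherent sheaves, and the simple ones are the irreducible bundles on closed conjugacy classes. In general, consider bimodules over $B_u\times\CC$. In their tube category a $B_u$-bimodule $X$ is a summand of $B_u\otimes X\otimes B_u$. For any representation $V$, a rotation identifies $B_u\otimes V\otimes B_u$ with the representation $V\otimes B_u$, which contains $V$. So the full subcategories attached to $B_u$ and to $\CC$ have the same modules. This proves (b).

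\sh{1.10} Let $\om J=J$. Let $Q$ be the completion, along the augmentation ideal, of the group algebra over $\ZZ_\ell$ of the cocharacter lattice of $G$. Let $\cB_J$ be the category of Soergel $Q$-bimodules for $W_J$. The Frobenius acts on $\cB_J$ by an autoequivalence $\psi$ coming from the automorphism $e^\lambda\mapsto e^{q\lambda}$ of $Q$. Let $\tilde\cT_{J,\om}$ be the $\ZZ_\ell$-linear category whose objects are those of $\cB_J\om$, and whose morphisms are defined as in 1.8 from $C\in\cB_J$ and $f:CX\to X'\psi(C)$.

\stm{Theorem 1.11}{{\rm(i)} Consider the ind-completion of the category of constructible Borel equivariant $\bbq$-complexes on the flag manifold of $\bar P_J$. Deligne--Lusztig induction is fully faithful from the categorical trace of $\mathrm{Ad}(\om)Fr$ on this category to the derived category of representations of $\bar P_{J,\om}$.

{\rm(ii)} Assume that $\ell$ does not divide $|W_0|$. There is a fully faithful functor $X\mapsto\Pi_X$ from $\tilde\cT_{J,\om}$ to finitely generated projective $\ZZ_\ell\bar P_{J,\om}$-modules, whose image generates the sum of the unipotent blocks. These functors are compatible with $\Omega$, and they carry the inclusions for $J\subset J'$ to Harish-Chandra induction.}

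Part (i) is in \cite[Theorem 4.97]{Z}. Part (ii) combines three results: the identification of $\cB_J$ with the category of free monodromic tilting sheaves \cite{BR}, the monodromic version of (i) \cite{E1,Z}, and the projectivity of the Deligne--Lusztig induction $\Pi_X$ of a tilting sheaf \cite{E2,Z}. For these statements over $\ZZ_\ell$ see \cite[1.1]{E3}. The constructions are canonical for pinned groups. The assumption of connected centre made in \cite{E3} is harmless, since isogenies of degree prime to $\ell$ do not affect the categories involved. By construction, $\Pi_X$ is an iterated extension of shifted cohomology complexes of the torus coverings of Deligne--Lusztig varieties, on which $Q$ acts through the finite tori.

\section*{2. The main results}

\sh{2.1} Let $\cT$, $\cT_K$ be the tube categories of $\cH$, $\cH_K$. They are $\cA$-linear, with $v$ acting by $[C,f]\mapsto[C[1],f[1]]$. For $\om J=J$ let $\cT_{J,\om}$ be defined in the same way, with objects in $\cH_J\om$ and $C\in\cH_J$. Let $\cT^c$ be the full subcategory of $\cT$ formed by sums of objects of the various $\cH_J\om$. A superscript $\bullet$ means that $\Hom(X,X')$ is replaced by $\bigoplus_n\Hom(X,X'[n])$. For $\nu\in\CC^*$ a subscript $\nu$ denotes the specialization $v=\nu$. More generally, we consider $\cT$-modules with coefficients in a commutative $\cA$-algebra. The letter $\kappa$ denotes such an algebra which is an algebraically closed field.

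For $w$ in some $W_J\om$ we choose a reduced expression, and we let $X_w\in\cH$ be the direct image of the constant sheaf on the Bott--Samelson variety. Let $X_0$ be the sum of these finitely many $X_w$. Each object of $\cH_J\om$ is a summand of a sum of shifts of the $X_w$ with $w\in W_J\om$. The $X_w$ are even complexes, so only even shifts intervene between them.

\sh{2.2} A $\cT$-module $M$ is {\it $a$-bounded} if it vanishes on the objects of level $>a$, and on those of level $a$ and degree $>a$. Then $M(XY)=M(X\odot Y)$ for $X,Y\in\cJ_a$. By 1.8, the restriction of $M$ to $\cJ_a$ is a module $M^\flat$ over the tube category of $\cJ_a$. The functor $M\mapsto M^\flat$ is exact.

The {\it level} of a simple module $L$ is the largest level $a$ of an indecomposable object on which it is nonzero. We say that $L$ is {\it normalized} if it is $a$-bounded and $L^\flat\ne0$. The {\it shifts} of $L$ are the modules $X\mapsto L(X[n])$. We use the same terms for $\cT_K$.

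\sh{2.3} A representation $\pi\in\cU$ is {\it integral} if it has a stable admissible $\Lambda$-lattice. We then write $r_\ell(\pi)$ for the class of the reduction of this lattice in the Grothendieck group of representations over $k$. It is independent of the lattice. Our main result is part (iii) of the following theorem.

\stm{Theorem 2.4}{{\rm(i)} Let $\nu\in\CC^*$. For $\xi\in\fP$ there is a unique normalized simple $\cT_\nu$-module $L_\xi$ with $L_\xi^\flat\cong z_\xi$. Up to shift, the $L_\xi$ are precisely the simple $\cT_\nu$-modules which are nonzero on $\cT^c$.

Moreover, there is an integer $\ell_0$, depending only on the root system of $G$, with the following property. If $\ell>\ell_0$, then {\rm(ii)} and {\rm(iii)} hold for a suitable identification $\CC=\bbq$ and a suitable $\nu$ with $\nu^2=q^{\pm1}$.

{\rm(ii)} The functors in 1.11(ii) induce an equivalence between $\cT^{c\bullet}_\nu$-modules and unipotent representations of the groups $G_\om$ over $\bbq$. If $\pi_\xi$ corresponds to $L_\xi$, then $\xi\mapsto\pi_\xi$ is a bijection $\fP\to\cU$.

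{\rm(iii)} For $\xi\in\fP_\ell$ the representation $\pi_\xi$ is integral. There is a unique bijection $\xi\mapsto\bar\pi_\xi$ from $\fP_\ell$ to $\cU_\ell$ such that for all $\xi\in\fP_\ell$,
\[r_\ell(\pi_\xi)=\bar\pi_\xi+\sum_{\xi'\in\fP_\ell,\ a(\xi')<a(\xi)}n_{\xi,\xi'}\,\bar\pi_{\xi'},\qquad n_{\xi,\xi'}\in\mathbf N.\]
In particular, the $r_\ell(\pi_\xi)$ with $\xi\in\fP_\ell$ form a basis of $\ZZ[\cU_\ell]$.}

Part (i) is proved in 2.13, part (ii) in 2.16 and part (iii) in 2.17.

\sh{2.5} Fix $a,K,b$, and let $\bar\cH,\cM,\cN,\varphi$ be as in 1.6. We write $\bar P=P_{\bar\cH}$ and $E=P_{\cJ_a}$, and we set $\bar P_Y=\bar P(-,Y)$, $E_Y=E(-,Y)$. Let $X\in\cH_K$ be indecomposable of level $b$ and degree $\ge b$. Let $Y\in\cH$ be indecomposable of level $a$ and degree $\ge a$. We show:

(a) {\it If one of the two inequalities is strict, then $P_\cM(X,Y)=0$. On $\cJ_{K,b}\times\cJ_a$ we have
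\[P_\cM(X,Y)=\cA\otimes P_\cN(X,Y)=\cA\otimes E(\varphi X,Y),\]
compatibly with morphisms and rotations in each variable.}

Let $C\in\cM$ be indecomposable. By 1.6, the summands of $XCY$ in $\cM$ are shifts of objects of $\cN$, and their degrees are at least $\deg C+(\deg X-b)+(\deg Y-a)$. By 1.5(a), $\Hom(C,XCY)$ is therefore zero unless both inequalities are equalities and $C$ is a shift of an object of $\cN$. In the remaining case it is $\Hom(C,X\odot C\odot Y)$. Next consider a relation attached to $g:C\to C'$ and $f:C'\to XCY$, with $C,C'$ indecomposable and nonisomorphic. If $g\ne0$ then $\deg C>\deg C'$, hence $f=0$. So these relations are trivial, and we obtain the first equality. The factor $\cA$ accounts for the shifts of $C$. The second equality comes from the definition of $\varphi$.

Now let $C\in\cN$, $X_1,X_2\in\cJ_{K,b}$ and $f:C\to X_1X_2CY$. Write $X_2C=(X_2\odot C)\oplus C'$. The summands of $C'$ have degree $>a$, so $\Hom(C,X_1C'Y)=0$. Hence the diagonal block of $X_2f$ on $C'$ vanishes. Thus $[X_2C,X_2f]$ is the rotation of $[C,f]$ computed in $\cN$. The second variable is treated in the same way. This proves (a).

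(b) {\it The kernel of $\bar P_Y|_{\cT_K}\to P_\cM(-,Y)$ is the $\cT_K$-submodule generated by the values of $\bar P_Y$ on the objects of $\cH_K$ of level $>b$.}

The target vanishes on those objects. Conversely, by 1.8(a) the kernel is spanned by symbols $[UC,f]$ with $U\in\cH_K$ of level $>b$. By adjunction $f$ gives $f':C\to(U^*XU)CY$. Then $[UC,f]$ is the image of $[C,f']$ under the evident morphism $U^*XU\to X$ of $\cT_K$. This proves (b).

There are mirror images of (a) and (b), in which $\cH_K$ acts on the right. The proof of (a) also applies with $\cH$ in place of $\cH_K$ and with $b=a$. It gives:

(c) {\it For $Y\in\cJ_a$ the module $\bar P_Y$ is $a$-bounded, and $\bar P_Y^\flat=\cA\otimes E_Y$. If $Y$ has level $a$ and degree $>a$, then $\bar P_Y$ is $a$-bounded and $\bar P_Y^\flat=0$.}

Finally we have:

(d) {\it Any morphism $E_Y\to E_{Y'}$ lifts to a morphism $\bar P_Y\to\bar P_{Y'}$. The lift can be chosen so that for all $K,b$ it induces, through {\rm(a)}, the given map $E(\varphi X,Y)\to E(\varphi X,Y')$.}

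By 1.8(b) it is enough to lift a rotation from $Y_1\odot Y_2$ to $Y_2\odot Y_1$. We compose the inclusion into $Y_1Y_2$, the rotation to $Y_2Y_1$, and a projection to $Y_2\odot Y_1$. By (a) and (c) this has the required properties.

The arguments in 2.6--2.8 use only (c), (d) and 1.5. They apply equally to $\cT_K$.

\stm{Proposition 2.6}{Let $M$ be an $a$-bounded module over $\kappa$ with $M^\flat\ne0$. Then $M$ is nonzero on some object of level $a$ and degree $\le-a$.}

Suppose that this is false; then $a>0$. Choose $X\in\cJ_a$ and $0\ne m\in M(X)$. Let $n=3a$. Let $X_1=X$, and let $X_2,\dots,X_n$ be the unit object of $\cJ_a$. The object $U=X_1X_2\cdots X_n$ of $\bar\cH$ has degrees in $[a,(2n-1)a]$, and its part of degree $a$ is $X$. So we may regard $m$ as an element of $M(U)$. The morphisms $\eta_{X_i}$ define commuting operators $\eta_1,\dots,\eta_n$ on $\bigoplus_jM(U[2j])$.

The sum of the $\eta_i$ is $\eta_U$, which is compatible with the inclusion $X\to U$. Since $X[2a]$ has degree $-a$, we obtain
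\[(\eta_1+\dots+\eta_n)^am=0.\tag{a}\]
Next, $m$ comes from $M(X_1X')$, where $X'=X_2\odot\dots\odot X_n$. The summands of $X_1X'[4a]$ have degree $\le-a$. Hence $\eta_1^{2a}m=0$. A rotation of the factors intertwines each $\eta_i$ with a nonzero multiple of itself, the scalar being a power of $v^2$. So the same argument gives
\[\eta_i^{2a}m=0\qquad(1\le i\le n).\tag{b}\]

The algebra $\kappa[\eta_1,\dots,\eta_n]/(\eta_i^{2a})$ is the cohomology of $(\mathbf P^{2a-1})^n$. By the hard Lefschetz theorem, multiplication by $(\sum\eta_i)^a$ maps onto its part of polynomial degree $d$ whenever $2d-a\ge n(2a-1)$. As $n=3a$, this holds for $d=(n-1)a$. By (a) and (b), every polynomial in the $\eta_i$ which is homogeneous of degree $(n-1)a$ kills $m$.

On the other hand, $\eta'=\sum_i(\eta_1+\dots+\eta_i)$ is ample on the $n$-fold convolution variety, which embeds in $Fl^n$. By the relative hard Lefschetz theorem, $\eta'^{(n-1)a}$ induces an isomorphism from the part of $U$ of degree $a$ to its part of degree $(2n-1)a$. Thus the composite $X\to U\to U[2(n-1)a]$ is split injective, and $\eta'^{(n-1)a}m\ne0$. This contradiction proves the proposition.

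\sh{2.7} Let $\cO$ be a commutative $\cA$-algebra. Let $z$ be a module over the tube category of $\cJ_a$, with coefficients in $\cO$. Write $z$ as the cokernel of a map between sums of modules $\cO\otimes E_Y$. Lift this map by 2.5(d) to the corresponding sums of modules $\cO\otimes_\cA\bar P_Y$, and let $N(z)$ be the cokernel. It is $a$-bounded and $N(z)^\flat=z$.

Take the submodule of $N(z)$ generated by its values on $\cJ_a$, and divide it by its largest submodule vanishing on $\cJ_a$. We obtain a module $\MM(z)$ with the following property.

(a) {\it $\MM(z)$ is $a$-bounded and is generated by $\MM(z)^\flat=z$. For each $X$, the maps $\MM(z)(X)\to z(Y)$ given by all morphisms $X\to Y$ in $\cT$ with $Y\in\cJ_a$ are jointly injective.}

If $\cO=\kappa$ and $z$ is simple, then (a) shows that $\MM(z)$ is simple. We then denote it by $L(z)$.

\stm{Theorem 2.8}{Every simple $\cT$-module over $\kappa$ has a unique normalized shift. The map $L\mapsto L^\flat$ is a bijection from normalized simple modules of level $a$ to simple modules over the tube category of $\cJ_a$. For such $L$, the degrees of the objects of level $a$ on which $L$ is nonzero have maximum $a$ and minimum $-a$.}

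We extend scalars to $\kappa$. Let $L$ be simple of level $a$. It is a quotient of a shift of some $\bar P_Y$ with $Y\in\cJ_a$. By 2.5(c), the degrees in question are bounded above, so $L$ has a unique normalized shift. Assume that $L$ is normalized. By 2.6, $L(Y^*)\ne0$ for some $Y$ of level $a$ and degree $\ge a$. For any such $Y$ there is a surjection $\bar P_Y\to L$. As $L^\flat\ne0$, 2.5(c) forces $\deg Y=a$. This proves the last assertion.

For any $Y'\in\cJ_a$ the map
\[\Hom(\bar P_{Y'},L)\to\Hom(E_{Y'},L^\flat)\]
is bijective. It is injective because a nonzero map to $L$ is onto. It is surjective because a map $E_{Y'}\to L^\flat$ factors through the surjection $E_Y\to L^\flat$, so that 2.5(d) applies. In particular every nonzero map $E_{Y'}\to L^\flat$ is onto. Hence $L^\flat$ is simple.

Let $L_1,L_2$ be normalized simple modules with $L_1^\flat=L_2^\flat$. A surjection $E_Y\to L_1^\flat$ lifts to a map $\bar P_Y\to L_1\oplus L_2$ whose two components are onto. This map is not onto, since on $\cJ_a$ its image is the diagonal. Hence $L_1\cong L_2$. By 2.7 every simple $z$ occurs. The theorem is proved.

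\smallskip
We record what happens in families. Let $\cO$ be a noetherian domain and $\kappa$ an algebraic closure of its fraction field. Assume that the values of $z$ are finitely generated projective $\cO$-modules, and that $\kappa\otimes z$ is simple. By 2.7(a), $\MM(z)$ is torsion free and $\kappa\otimes\MM(z)=L(\kappa\otimes z)$. Moreover:

(a) {\it If $\MM(z)(X)$ has finite rank, it is finitely generated over $\cO$.}

Indeed, finitely many of the maps in 2.7(a) are then jointly injective.

(b) {\it Let $x:\cO\to\CC$ be a point at which the fibre $z_x$ is simple. Then $\MM(z)_x$ has a unique maximal submodule, which contains all proper submodules. The quotient is $L(z_x)$, and all simple subquotients of the maximal submodule have level $<a$.}

The module $\MM(z)_x$ is generated by $z_x$, so a submodule is proper if and only if it vanishes on $\cJ_a$. By the theorem, applied over $\kappa$, a proper submodule can be nonzero on objects of level $a$ only in degrees belonging to $[-a,a-1]$. By the theorem, applied over $\CC$, this interval is too short for a simple module of level $a$.

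\stm{Proposition 2.9}{The morphisms of $\cT^c$ are generated by those of the categories $\cT_{J,\om}$ together with the isomorphisms $[\alpha,1]:X\to\alpha X\alpha^{-1}$, $\alpha\in\Omega$.}

Call a morphism {\it good} if it is generated in this way. Let $X\in\cH_J\om$ and $X'\in\cH_{J'}\om$; there are no morphisms between objects with different $\om$. Let $\Sigma_n$ be the union of the double cosets $P_{J'}wP_J$ with $|w|\le n$, and let $U=\Sigma_n-\Sigma_{n-1}$. We show by induction on $n$ that $[C,f]:X\to X'$ is good when $C$ is supported on $\Sigma_n$. By 1.5(b), 1.8(a) and the induction hypothesis, $[C,f]$ depends modulo good morphisms only on the restriction of $(C,f)$ to $U$.

By 1.8(a) we may assume that $C=C'\LL_wC''$, where $C'\in\cH_{J'}$, $C''\in\cH_J$, and $w$ has length $n$ and is minimal in its double coset. By adjunction, $[C,f]$ is a composite
\[X\to C''XC''^*\to C'^*X'C'\to X'\]
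of symbols whose first entries are $C''$, $\LL_w$, $C'$. The outer two are good. So we may assume that $C=\LL_w$.

On $U$, the complexes $\LL_wX$ and $X'\LL_w$ are supported on the closed sets $IwP_J\om$ and $P_{J'}\om wI$. These are disjoint unless $w\om=\om w$, which we now assume. Their intersection is $IwP_H\om$, where $H=J\cap w^{-1}J'w$. Let $Y$ be the restriction of $X$ to $P_H\om$ and let $g:X\to Y$ be the natural map. By 1.5(c), $Y\in\cH_H\om$. On $U$, the morphism $f$ factors through $\LL_wg:\LL_wX\to\LL_wY$.

The element $w$ sends the simple roots in $H$ to simple roots. We apply \cite[\S5]{De} to the Coxeter group of $\om$-fixed points. This gives $w=w_1\cdots w_r\alpha$, with $\alpha\in\Omega$ and $|w|=\sum|w_i|$, and $\om$-stable sets $H_0=wHw^{-1},H_1,\dots,H_r=\alpha H\alpha^{-1}$, with the following properties. The element $w_i$ commutes with $\om$ and sends the simple roots in $H_i$ to those in $H_{i-1}$. Also $w_i\in W_{J_i}$ for an $\om$-stable $J_i\subsetneq S$ containing $H_{i-1}$ and $H_i$.

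Transporting $Y$ step by step gives objects $Y_i\in\cH_{H_i}\om$, with isomorphisms $\LL_{w_i}Y_i\cong Y_{i-1}\LL_{w_i}$ over $Iw_iP_{H_i}\om$. By 1.5(b) these extend to morphisms $\gamma_i$ in $\cH_{J_i}\om$. Composing $[\alpha,1]$ and the $[\LL_{w_i},\gamma_i]$ we obtain a good morphism $[C_1,\gamma]:Y\to Y_0$, where $C_1=\LL_{w_1}\cdots\LL_{w_r}\alpha$. The object $C_1$ is supported on $\Sigma_n$ and agrees with $\LL_w$ on $U$.

The cone of $\gamma_i$ is supported on sets $IyP_{H_i}\om$ with $y<w_i$. Hence the cone of $\gamma$ is supported on sets $IyP_H\om$ with $|y|<n$. Thus $\gamma$ is an isomorphism on $U$.

Finally, $X'\mapsto(X'\LL_w)|_U$ is fully faithful on $\cH_{J'}\om$, because $w$ is minimal in $W_{J'}w$. So there is $g':Y_0\to X'$ such that $f=(g'\LL_w)\gamma(\LL_wg)$ on $U$. Therefore $[\LL_w,f]$ differs from $g'[C_1,\gamma]g$ by a good morphism. The proposition is proved.

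\sh{2.10} In this subsection we identify $\CC$ with $\bbq$ in any way, and we fix a square root of $q$. Frobenius acts on $\mathrm{Ext}^n$ between Bott--Samelson complexes by $q^{n/2}$. Hence the natural Weil structures of weight zero give a monoidal isomorphism $Fr^*\cong1$ on $\cH$, which is compatible with the shift $[1]$ up to a factor $q^{\pm1/2}$.

Let $X\in\cH$ be supported on the component $\om$, and view it as a complex on $Fl\times Fl$. Let $\sigma=\om Fr:Fl\to Fl$. Let $\HH(X)$ be the cohomology with compact support of the inverse image of $X$ under $x\mapsto(x,\sigma x)$. The support is locally of finite type \cite{HV}, and $\HH(X)$ is a graded smooth representation of $G_\om$. The space $\HH(XY)$ is the cohomology of the variety of pairs $(x,y)$ with coefficients in $X(x,y)\otimes Y(y,\sigma x)$. The universal homeomorphism $(x,y)\mapsto(y,\sigma x)$ identifies it with $\HH(YX)$. So $\HH$ is a functor on $\cT_\nu$, for some $\nu$ with $\nu^2=q^{\pm1}$.

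If $X\in\cH_J\om$, then $\HH(X)$ is compactly induced from a graded $\bar P_{J,\om}$-module $\HH_J(X)$. For $X=\LL_w$, this module is the intersection cohomology of the closure of a Deligne--Lusztig variety. We show:

(a) {\it $\HH_J$ is fully faithful on $(\cT^\bullet_{J,\om})_\nu$.}

By 1.11(i), $\Hom_{\bar P_{J,\om}}(\HH_JX,\HH_JX')$ is the cohomology of a Hochschild complex. The algebra is the derived endomorphism algebra of $C=\bigoplus_{w\in W_J}\LL_w$, and the bimodule is $\mathrm{RHom}(CX,X'C)$, twisted by Frobenius on one side. Filter by the Hochschild degree $i$. In the resulting spectral sequence a class of internal degree $n$ has Frobenius weight $n$ and total degree $n-i$. The differentials after the first one change $n$, so they vanish. The abutment is pure, since the intersection cohomology of a projective variety is pure. Hence only $i=0$ contributes. The term with $i=0$ is by definition the space of morphisms in $(\cT^\bullet_{J,\om})_\nu$. This proves (a).

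Let $K=(J,\Omega')$ and $\om\in\Omega'$. A morphism $X\to X'$ in $\cT_K$ is the same as a collection of morphisms $\alpha X\alpha^{-1}\to X'$ in $\cT_{J,\om}$, indexed by $\alpha\in\Omega'$. So (a) gives:

(b) {\it The idempotent completion of $(\cT_K)_\nu$ is the sum over $\om\in\Omega'$ of the categories of finite dimensional graded unipotent representations of $\bar K_\om$. In particular it is semisimple.}

Let $\cS_\nu$ be the additive category generated by the $(\cT^\bullet_{J,\om})_\nu$ and the isomorphisms $[\alpha,1]$. The only relations imposed are compatibility with the inclusions $J\subset J'$, naturality of $[\alpha,1]$, and multiplicativity in $\alpha$. By (a), an $\cS_\nu$-module is a family as in 1.2 whose members are unipotent. By 1.2, the composite $\cS_\nu\to\cT^{c\bullet}_\nu\to\{\text{representations}\}$ is therefore fully faithful. The first functor is full by 2.9. We deduce:

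(c) {\it $\cS_\nu=\cT^{c\bullet}_\nu$. Its modules are the functors $X\mapsto(\HH(X)\otimes V)_{G_\om}$, for unipotent representations $V$ of the groups $G_\om$.}

In particular all these modules can be graded. Changing the square root of $q$ replaces $\nu$ by $-\nu$. Inversion in $G(\FF')$ reverses convolution and replaces $\nu$ by $\nu^{-1}$. So $\cS_\nu=\cT^{c\bullet}_\nu$ for all four values of $\nu$ with $\nu^2=q^{\pm1}$, and the resulting categories are isomorphic.

\smallskip
We say that $\kappa$ is {\it regular} if all endomorphism algebras in the categories $\kappa\otimes_\cA\cT_K$ are semisimple. These algebras are finite over $\cA$ before specialization, and (b) applies to infinitely many $\nu$. Hence $\kappa$ is regular whenever $\cA\to\kappa$ is injective.

The tube category of $\cJ_{K,b}$ is semisimple, with finitely many simple modules \cite{ENO}. Let $\cR$ be the $\CC$-vector space with basis these simple modules, for all $K$ and $b$. By 2.8, the basis also indexes the simple $\cT_K$-modules over any $\kappa$, up to shift. So a $\cT$-module $M$ whose restrictions to all $\cT_K$ have finite length has a class $[M]\in\cR$. For a simple module $z$ over the tube category of $\cJ_a$, let $\langle z\rangle\in\cR$ be the sum of the classes of the modules $z\circ\varphi_{K,b}$.

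\stm{Proposition 2.11}{Let $\kappa$ be regular and let $z$ be as above. The restrictions of $L(z)$ to the $\cT_K$ have finite length, and $\langle z\rangle-[L(z)]$ is a finite sum of classes of simple modules of level $<a$.}

We first show that if $L$ is a normalized simple $\cT$-module of level $a$, then all simple constituents of $L|_{\cT_K}$ are normalized. Such a constituent is represented by an object $\rho$ of the idempotent completion of $\kappa\otimes\cT_K$. Let $b$ be its level. There are no nonzero morphisms of $\kappa\otimes\cT_K$ between $\rho$ and objects of level $>b$. By 2.8, $\rho$ is a summand of objects $X,X'$ of level $b$ and degrees $m,m-2b$, for some $m$. We must show that $m=b$.

By 2.8, $L$ is nonzero on $Y^*$ and on $Y'$, for some $Y,Y'\in\cJ_a$. Since $L$ is simple and $L(\rho)\ne0$, there are nonzero morphisms $Y^*\to\rho$ and $\rho\to Y'$ in the tube category of $\bar\cH$ over $\kappa$. By 2.5(b) the first one survives in $P_\cM(X,Y)$, so $m\le b$ by 2.5(a). The mirror argument, applied to the second one, gives $\deg X'^*=2b-m\le b$. Hence $m=b$.

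For any $\cT$-module $M$, let $[M]_0$ count only the normalized constituents of the $M|_{\cT_K}$. This is additive in exact sequences. Divide $N(z)|_{\cT_K}$ by its constituents of level $>b$. By 2.5(a),(b),(d), the quotient is $b$-bounded, and its restriction to $\cJ_{K,b}$ is $z\circ\varphi_{K,b}$. Therefore $[N(z)]_0=\langle z\rangle$; in particular this class is finite.

It follows that $\langle z\rangle$ is the sum of the $[L']_0$ for finitely many simple subquotients $L'$ of $N(z)$. By the first part of the proof, $[L']_0$ is $[L']$ if $L'$ is normalized and is $0$ otherwise. Since $N(z)$ is $a$-bounded and $N(z)^\flat=z$, the only normalized simple subquotient of level $\ge a$ is $L(z)$, and it occurs once. The proposition follows.

\sh{2.12} Let $s\in\Gamma_u$ be semisimple and let $X\in\cJ_{K,b}$. We show:

(a) {\it $Z(s)^0$ acts trivially on $\cF_s(\varphi X)$. Hence $\langle z_\xi\rangle=0$ for $\xi\in\tilde\fP-\fP$.}

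Let $T\subset Z(s)$ be a torus. Decompose the bundle $\cF(\varphi X)|_{sT}$ into eigenbundles for $s$ and $T$. By 1.9(a), applied to $X$ and the unit of $\cJ_{K,b}$, there is an endomorphism $\theta$ of $X$ in the tube category of $\cJ_{K,b}$ which acts on the fibre at $st$ as the element $st$, for all $t\in T$. On an eigenbundle with character $\chi$ of $T$, it acts as a nonzero constant times $\chi(t)$. But $\theta$ belongs to a finite dimensional algebra, so it has finitely many possible eigenvalues. Hence $\chi=1$. As $Z(s)^0$ is reductive, (a) follows.

For a semisimple $h\in Z(s)$ we set
\[\Theta(u,s,h)=\sum_\phi\mathrm{tr}(h,\phi)\langle z_{(u,s,\phi)}\rangle\in\cR.\]
This is the sum of the classes of the $h$-eigenspaces of the modules $\cF_s\circ\varphi_{K,b}$, each multiplied by its eigenvalue. Let $T$ be a torus centralizing $s$ and $h$. Over $sT$ these eigenspaces form vector bundles of modules over a semisimple algebra, so their classes are constant. Together with (a), this shows that $\Theta(u,st,ht')=\Theta(u,s,h)$ for $t,t'\in T$. We obtain a linear map $\Theta:\CC[\cY]\to\cR$, and $\langle z_\xi\rangle=\Theta[\xi]$ for $\xi\in\fP$. All of this holds over any $\kappa$.

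Let $\cR_{<a}$ be the span of the $\Theta(u,s,h)$ with $a(u)<a$. From 2.11 and 1.9(b) we obtain, by induction on the level:

(b) {\it Let $\kappa$ be regular and $\xi\in\tilde\fP$. If $\xi\notin\fP$ then $[L(z_\xi)]=0$. If $\xi\in\fP$ then $[L(z_\xi)]\in\Theta[\xi]+\cR_{<a(\xi)}$.}

Now take $\nu$ as in 2.10. By 2.10(c), every $V\in\cU$ gives a simple $\cT^c_\nu$-module, and any simple module over a full subcategory is the restriction of a simple module. By 2.10(b), the class of the latter in $\cR$ records the characters in 1.4. So by (b) and 1.4, the image of $\Theta$ has dimension at least $|\cY|$. Thus $\Theta$ is injective, and 1.3(b) gives
\[\Theta[\xi]\notin\cR_{<a(\xi)}\qquad\text{for all }\xi\in\fP.\tag{c}\]

\sh{2.13} We prove 2.4(i). Let $\nu\in\CC^*$, and let $\kappa$ be an algebraic closure of $\CC(v)$. Specializing $\cA$-lattices at $\nu$ defines a decomposition map $d:\cR\to\cR$ for the categories $\cT_K$. By 2.8(b), applied to $\cT_K$, it is unitriangular with respect to the level. Hence $d$ is invertible.

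Let $\xi\in\tilde\fP$, and let $L_\xi$ be the $\cT_\nu$-module $L(z_\xi)$. Set $\MM=\MM(\cA\otimes z_\xi)$. By 2.11 and 2.8(a), the restrictions of $\MM$ to the $\cT_K$ are lattices. Hence
\[[\MM_\nu]=d[L(\kappa\otimes z_\xi)].\]
If $\xi\notin\fP$, this is zero by 2.12(b), so $L_\xi$ vanishes on $\cT^c$.

Let $\xi\in\fP$. By 2.8(b), $[\MM_\nu]-[L_\xi]$ is a sum of classes of simple modules of smaller level. By 2.12(b) and induction on the level, we find that
\[[L_\xi]\in d\bigl(\Theta[\xi]+\cR_{<a(\xi)}\bigr).\]
This is nonzero by 2.12(c), so $L_\xi$ does not vanish on $\cT^c$. In view of 2.8 and 1.9(b), this proves 2.4(i).

\sh{2.14} Let $j=(u,Z(s),\phi)$ be as in 1.3(a). On each component of $D_j$ which meets $D'_j$, we apply 2.7 to $\cA\otimes\Hom_{Z(s)}(\phi,\cF|_{D_j})$. We evaluate the result on all shifts of $X_0$ and take the direct sum. By 2.11 and 2.8(a) we obtain a finitely generated graded module $\MM_j$ over $\cA\otimes\CC[D_j]$, torsion free on each component.

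Let $\bA$ be the image of $\End_{\cT^\bullet}(X_0)$ in $\prod_j\End(\MM_j)$. This graded $\cA$-algebra has finitely many nonzero degrees. It embeds in a finite product of matrix algebras over fields, so it satisfies a standard polynomial identity.

We specify generators. By 2.9, $\bA$ is generated by symbols $[C,f]:X_w\to X_{w'}$. Here $C=X_y\alpha$ with $y\in W_J$ and $\alpha\in\Omega$, both $w'$ and $\alpha w\alpha^{-1}$ lie in $W_J\om$, and $f$ is homogeneous. Equivariant cohomology identifies the morphisms $f$ with morphisms of Bott--Samelson bimodules over the symmetric algebra of the cocharacter space. (We identify this space with its dual by an invariant form.) The bimodules are defined over $\ZZ[1/|W_0|]$. We let $f$ run over bases over this ring, in the finitely many degrees where $\bA$ is nonzero. This gives a finite set $\Xi$ of generators.

For $\xi\in\fP$ represented by $s\in D'_j$, and for $\nu\in\CC^*$, let $M(\xi,\nu)$ be the fibre of $\MM_j$ at $(s,\nu)$. We show the following, for every choice of representatives.

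(a) {\it The $\bA_\nu$-module $M(\xi,\nu)$ has a unique maximal submodule. The quotient $L(\xi,\nu)$ depends only on $\xi$ and $\nu$. The map $\xi\mapsto L(\xi,\nu)$ is a bijection from $\fP$ to the simple $\bA_\nu$-modules. The composition factors of the maximal submodule are of the form $L(\xi',\nu)$ with $a(\xi')<a(\xi)$.}

For graded modules up to shift, this follows from 2.4(i) and 2.8(b) by restriction to the full subcategory $\cT^c$. It remains to forget the grading. A simple $\bA_\nu$-module is finite dimensional, since $\bA_\nu$ is finitely generated and satisfies a polynomial identity. Homogeneous elements of nonzero degree are nilpotent, so they have trace zero. Hence the module is isomorphic to all its twists by the grading automorphisms, and it admits a grading, unique up to shift. Finally, the radical of a finite dimensional graded algebra is graded. This proves (a).

\sh{2.15} Choose a finitely generated subring $R\subset\CC$, containing $1/|W_0|$, over which the $\MM_j$ and the action of $\Xi$ are defined. Let $\bA_R$ be the $R[v,v^{-1}]$-algebra generated by $\Xi$ in the endomorphisms of these models. By flatness, $\CC\otimes_R\bA_R=\bA$.

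Given a homomorphism from $R$ to an algebraically closed field $k'$, statement 2.14(a) makes sense over $k'$, with $\fP(k')$ in place of $\fP$ and with all $\nu\in k'^*$. The polynomial identity bounds the dimensions of the simple modules independently of $k'$. The dimensions of the $M(\xi,\nu)$ are also bounded. The $\bA_R$-module structures on a space of given dimension form an affine scheme of finite type over $R$, since $\Xi$ is finite and $R$ is noetherian. So 2.14(a) is a first order statement with coefficients in $R$. By Chevalley's theorem, it holds on a constructible subset of $\mathrm{Spec}\,R$, and this subset contains the generic point. After inverting one element of $R$, we may therefore assume:

(a) {\it Statement 2.14(a) holds for every $R\to k'$ and every $\nu\in k'^*$.}

After inverting an integer $n$, the ring $R$ is finite over a polynomial ring over $\ZZ[1/n]$. For $\ell>n$, send the variables to algebraically independent elements of $\ZZ_\ell$. This extends to an isomorphism $\CC\cong\bbq$ under which $R\subset\Lambda$.

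We choose $\ell_0$ larger than $n$ and $|W_0|$. We also take it larger than the difference between the top degree of $\bA$ and the lowest degree of a nonzero $f$ as in 2.14. None of these choices involves $q$. From now on $\ell>\ell_0$, and $\CC=\bbq$ as above.

\sh{2.16} Let $Q'$ and $Q''$ be the completed symmetric algebras of the cocharacter lattice, over $\ZZ_\ell$ and $\QQ_\ell$ respectively. We embed $Q$ in $Q''$ by $e^\lambda\mapsto\exp\lambda$. This is $W_0$-equivariant, and it carries $e^\lambda\mapsto e^{q\lambda}$ to the automorphism which multiplies polynomials of degree $i$ by $q^i$. Extension of scalars therefore gives functors
\[\tilde\cT_{J,\om}\to(\cT^\bullet_{J,\om})_\nu\tag{a}\]
for some $\nu\in\Lambda$ with $\nu^2=q^{\pm1}$. A symbol $[C,f]$ goes to the sum of the symbols of the homogeneous components of $f$; this sum is finite by 2.10(a). The functors (a) are compatible with inclusions and with $\Omega$. We show:

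(b) {\it The functor {\rm(a)} is identified with the passage from $\Pi_X$ to the unipotent part of $\bbq\otimes\Pi_X$.}

After tensoring with $\bbq$, the functor (a) is full, and its source is semisimple by 1.11(ii). Hence it is the projection to a certain set of isotypic components. On these the augmentation ideal of $Q$ acts nilpotently. By the last sentence of Section 1, they are unipotent. By 2.10(a), their number equals the number of irreducible unipotent representations of $\bar P_{J,\om}$. This proves (b).

By (b) and 1.2, the $\cS_\nu$-modules are the unipotent representations of the groups $G_\om$. We have $\cS_\nu=\cT^{c\bullet}_\nu$ by 2.10(c), and its simple modules are given by 2.4(i). This proves 2.4(ii).

An element of $\End_{\cT^\bullet_\nu}(X_0)$ which is zero in $\bA_\nu$ kills every $L_\xi$. It is then zero, since the irreducible representations of a reductive $p$-adic group separate the elements of its Hecke algebra. So $\End_{\cT^\bullet_\nu}(X_0)=\bA_\nu$.

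Let $\Pi$ be the sum of the representations of the groups $G_\om$ compactly induced from the $\Lambda\otimes\Pi_X$, where $X$ runs over the Bott--Samelson bimodules corresponding to the summands $X_w$ of $X_0$. By 1.2 and 1.11(ii), $\Pi$ is a projective generator of the direct factor of the depth zero category over $\Lambda$ in which all $V_J$ lie in unipotent blocks. The same results show that $\End(\Pi)$ is generated by symbols $[C,f]$ as in 2.14, with $f$ now a morphism of $Q$-bimodules. Passage to the unipotent part gives a homomorphism $\End(\Pi)\to\bA_\nu$. We show:

(c) {\it Its image $\bA_\Lambda$ is the $\Lambda$-algebra generated by $\Xi$.}

Send each element $\lambda$ of a basis of the cocharacter lattice to
\[\sum_{0<i<\ell}(-1)^{i-1}(e^\lambda-1)^i/i\in Q.\]
Extend linearly and average over $W_0$. This defines a $W_0$-equivariant automorphism $\tau$ of $Q''$ with $\tau(Q')=Q$, such that $\tau-1$ raises polynomial degrees by at least $\ell-1$.

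Now $\tau$ acts on each Bott--Samelson bimodule over $Q''$. The morphisms defined over $Q$ are exactly the $\tau f\tau^{-1}$ with $f$ defined over $Q'$. By the choice of $\ell_0$, all homogeneous components of $\tau f\tau^{-1}-f$ have degree larger than the top degree of $\bA$. So $f$ and $\tau f\tau^{-1}$ have the same symbol in $\bA_\nu$. As $f$ varies, these symbols span the same $\ZZ_\ell$-module as $\Xi$. This proves (c).

\sh{2.17} We prove 2.4(iii). We identify the representations in the direct factor above with $\End(\Pi)$-modules, through $V\mapsto(\Pi\otimes V)_{G_\om}$. Let $\bar\nu\in k$ be the image of $\nu$, and let $\bA_k$ be the specialization of $\bA_R$ along $R\to k$, $v\mapsto\bar\nu$. By 2.16(c) we have a surjection $\bA_k\to k\otimes_\Lambda\bA_\Lambda$. By 2.15(a), the simple $\bA_k$-modules are the $L(\xi,\bar\nu)$ with $\xi\in\fP(k)=\fP_\ell$.

Let $V\in\cU_\ell$. By definition, $V$ is a subquotient of a representation compactly induced from a $\Lambda$-lattice in a unipotent representation of some $\bar P_{J,\om}$. That representation is torsion free, with unipotent generic fibre. Hence $\End(\Pi)$ acts on the corresponding module through $\bA_\Lambda$. So $V$ corresponds to a simple $\bA_k$-module, and we obtain an injection $\cU_\ell\to\fP_\ell$.

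Conversely, let $\xi\in\fP_\ell$ be represented by $s\in D'_j$. Then $(s,\nu)$ is a point with values in $\Lambda$. Let $M_\Lambda$ be the fibre at this point of our $R$-model of $\MM_j$. It is finitely generated over $\Lambda$, and we have
\[\bbq\otimes M_\Lambda=M(\xi,\nu),\qquad k\otimes M_\Lambda=M(\xi,\bar\nu).\]
The image of $M_\Lambda$ in $L(\xi,\nu)$ is a lattice stable under $\Xi$, hence under $\bA_\Lambda$. Thus $\pi_\xi$ is integral.

The reduction of this lattice is a nonzero quotient of $M(\xi,\bar\nu)$. By 2.15(a), it contains $L(\xi,\bar\nu)$ exactly once, and its other composition factors are of the form $L(\xi',\bar\nu)$ with $a(\xi')<a(\xi)$. In particular $L(\xi,\bar\nu)$ corresponds to a constituent $\bar\pi_\xi$ of $r_\ell(\pi_\xi)$, and such a constituent lies in $\cU_\ell$. So our injection is a bijection, and the formula in 2.4(iii) holds.

The formula determines $\bar\pi_\xi$ by induction on $a(\xi)$. It can be inverted over $\ZZ$, because $a(\xi)$ takes only finitely many values. This completes the proof of Theorem 2.4.

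\sh{2.18} We conclude with the case $G=PGL_2$. For a simple reflection $w$, the unipotent part of the projective module attached to $X_w$ is a multiple of the Steinberg representation of $PGL_2(F_q)$. Hence the triples with $u=1$ correspond to the generic representations of the split form. The four triples with $u\ne1$ correspond to the unramified characters of the two forms. Thus our labelling follows the convention of Zelevinsky, as in \cite{V1}, rather than that of Langlands.

Assume that $\ell$ is large and divides $q+1$. Then one of the principal series representations $\pi_\xi$ ($\xi\in\fP_\ell$) has a reduction of length three. Two of the constituents are characters. The third one is $\bar\pi_\xi$; it is cuspidal and has no Iwahori fixed vectors.

\begin{thebibliography}{MMMTZ}
\bibitem[ACR]{ACR} A.-M. Aubert, D. Ciubotaru and B. Romano, {\it A nonabelian Fourier transform for tempered unipotent representations, II}, arXiv:2606.14485.
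\bibitem[BKK]{BKK} R. Bezrukavnikov, I. Karpov and V. Krylov, {\it A geometric realization of the asymptotic affine Hecke algebra}, preprint, 2023.
\bibitem[BO]{BO} R. Bezrukavnikov and V. Ostrik, {\it On tensor categories attached to cells in affine Weyl groups II}, Adv. Stud. Pure Math. 40 (2004).
\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, {\it A topological approach to Soergel theory}, in: Representation theory and algebraic geometry, Birkh\"auser, 2022.
\bibitem[Br]{Br} T. Braden, {\it Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[BDT]{BDT} O. Brunat, O. Dudas and J. Taylor, {\it Unitriangular shape of decomposition matrices of unipotent blocks}, Ann. of Math. 192 (2020).
\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, {\it Local Langlands in families: the banal case}, preprint, 2024.
\bibitem[De]{De} V. Deodhar, {\it On the root system of a Coxeter group}, Comm. Algebra 10 (1982).
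\bibitem[E1]{E1} A. Eteve, {\it Free monodromic Hecke categories and their categorical traces}, arXiv:2412.13323.
\bibitem[E2]{E2} A. Eteve, {\it Tilting representations of finite groups of Lie type}, preprint.
\bibitem[E3]{E3} A. Eteve, {\it Generic unipotent representations of finite reductive groups}, arXiv:2611.16014.
\bibitem[G1]{G1} M. Geck, {\it Kazhdan--Lusztig cells and decomposition numbers}, Represent. Theory 2 (1998).
\bibitem[G2]{G2} M. Geck, {\it On the induction of Kazhdan--Lusztig cells}, Bull. London Math. Soc. 35 (2003).
\bibitem[HV]{HV} U. Hartl and E. Viehmann, {\it The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. 656 (2011).
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, {\it Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
\bibitem[La]{La} T. Lanard, {\it Equivalence of categories between coefficient systems and systems of idempotents}, Represent. Theory 25 (2021).
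\bibitem[L1]{L1} G. Lusztig, {\it Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, Princeton University Press, 1984.
\bibitem[L2]{L2} G. Lusztig, {\it Cells in affine Weyl groups}, Adv. Stud. Pure Math. 6 (1985); II, J. Algebra 109 (1987); III, J. Fac. Sci. Univ. Tokyo 34 (1987); IV, ibid. 36 (1989).
\bibitem[L3]{L3} G. Lusztig, {\it Cells in affine Weyl groups and tensor categories}, Adv. Math. 129 (1997).
\bibitem[L4]{L4} G. Lusztig, {\it Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Notices (1995), 517--589.
\bibitem[L5]{L5} G. Lusztig, {\it On the representations of disconnected reductive groups over $F_q$}, arXiv preprint, 2011.
\bibitem[L6]{L6} G. Lusztig, {\it Unipotent representations as a categorical centre}, Represent. Theory 19 (2015).
\bibitem[MMMTZ]{MMMTZ} M. Mackaay, V. Mazorchuk, V. Miemietz, D. Tubbenhauer and X. Zhang, {\it Simple transitive 2-representations of Soergel bimodules for finite Coxeter types}, Proc. London Math. Soc. 126 (2023).
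\bibitem[MeS]{MeS} R. Meyer and M. Solleveld, {\it Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).
\bibitem[MiS]{MiS} A. M\'{\i}nguez and V. S\'echerre, {\it Repr\'esentations lisses modulo $\ell$ de $GL_m(D)$}, Duke Math. J. 163 (2014).
\bibitem[Re]{Re} W. Reeves, {\it Unipotent representations and the categorical trace of Frobenius}, arXiv:2609.39721.
\bibitem[RW]{RW} S. Riche and G. Williamson, {\it Tilting modules and the $p$-canonical basis}, Ast\'erisque 397 (2018).
\bibitem[V1]{V1} M.-F. Vign\'eras, {\it Induced $R$-representations of $p$-adic reductive groups}, Selecta Math. 4 (1998).
\bibitem[V2]{V2} M.-F. Vign\'eras, {\it Correspondance de Langlands semi-simple pour $GL(n,F)$ modulo $\ell\ne p$}, Invent. Math. 144 (2001).
\bibitem[X]{X} N. Xi, {\it Representations of affine Hecke algebras and based rings of affine Weyl groups}, J. Amer. Math. Soc. 20 (2007).
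\bibitem[Z]{Z} X. Zhu, {\it Tame categorical local Langlands correspondence}, arXiv:2504.07482.
\end{thebibliography}
\end{document}
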